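\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Pol}{\mathcal{P}}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title[Slow decay for the damped wave equation]{How slowly can waves on a square decay under a bounded damping?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the damped wave equation on a square with Dirichlet boundary conditions. For constant damping on a strip, Stahn proved that the square root of the energy of classical solutions decays like $t^{-2/3}$, and he asked whether a bounded damping can give a slower rate. We show that it can: there is a continuous damping, positive on a strip, for which the decay is no faster than $t^{-12/19-o(1)}$. Conversely, every bounded damping which is bounded below on a strip gives the rate $t^{-3/5}$. If it is bounded below only on an open set, the known rate $t^{-1/2}$ still improves by a power of $t$. Every nonzero bounded damping depending on one variable gives $t^{-2/3}$.
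\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main results}
Let $\Box=(0,\pi)^2$, with coordinates $x$ and $y$. A \emph{damping} is a nonnegative function $a\in L^\infty(\Box)$. A \emph{strip} is a set $I\times(0,\pi)$, where $I$ is a nonempty open interval. For the equation
\[
\begin{cases}
u_{tt}-\Delta u+2a(x,y)u_t=0 & \text{in }(0,\infty)\times\Box,\\
u=0 & \text{on }(0,\infty)\times\partial\Box,\\
(u,u_t)|_{t=0}=U_0,
\end{cases}
\]
we measure the decay of the energy by
\[
E(t,U_0)=\frac12\int_\Box\abs{\nabla u}^2+\abs{u_t}^2,\qquad \En(t)=\sup E(t,U_0)^{1/2}.
\]
The supremum runs over the unit sphere of $(H^2\cap H^1_0)\times H^1_0(\Box)$. Stahn \cite{Stahn} proved $\En(t)\approx t^{-2/3}$ when $a$ is a positive constant for $x<\sigma$ and zero for $x>\sigma$. Our first result shows that adding a small continuous damping can make the exponent worse.

\begin{Theorem}\label{thm:slow}
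Let $b$ be a damping which vanishes on a strip $S\subset\Box$. There is a continuous function $b_1\geq0$, vanishing outside $\overline S$ and as small as we like in the supremum norm, such that the damping $a=b+b_1$ satisfies
\[
\En(t)\gtrsim t^{-\alpha}\quad\text{for every }\alpha>\tfrac{12}{19}.
\]
\end{Theorem}

This bound holds for all large $t$. The second result limits how slow the decay can be. It assumes no regularity.

\begin{Theorem}\label{thm:decay}
Let $a\neq0$ be a damping.
\begin{enumerate}
\item[(a)] If $a$ depends only on $x$, then $\En(t)\lesssim t^{-2/3}$.
\item[(b)] If $a\geq a_0>0$ on a strip, then $\En(t)\lesssim t^{-3/5}$.
\item[(c)] If $a\geq a_0>0$ on a nonempty open set, then $\En(t)\lesssim t^{-1/2-\delta}$ for some $\delta>0$ depending only on that set.
\end{enumerate}
\end{Theorem}

\begin{Remark}
Part (a) is optimal by \cite{Stahn}. For the class in (b), the best exponent valid for all dampings lies between $3/5=0.6$ and $12/19=0.631\ldots$, so it is neither $1/2$ nor $2/3$. We do not determine its value, nor the exact rate of the example in Theorem~\ref{thm:slow}.
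\end{Remark}

\subsection{The semigroup approach}
The pair $U=(u,u_t)$ is given by $e^{-tA}U_0$, where
\[
A=\begin{pmatrix}0&-1\\-\Delta&2a\end{pmatrix},\qquad D(A)=(H^2\cap H^1_0)\times H^1_0(\Box).
\]
The semigroup is contractive on $\mathcal H=H^1_0\times L^2(\Box)$ with the energy norm, and $2E(t,U_0)=\norm{e^{-tA}U_0}_{\mathcal H}^2$.

\subsection{Classification of the main results}
Every nonzero damping gives the rate $t^{-1/2}$. This follows from the work of Anantharaman and L\'eautaud \cite{AL} and the observability theorem of Burq and Zworski \cite{BZ}; see \cite{LR,BH} for earlier results. Whether $t^{-1/2}$ is optimal was asked in \cite[Section 2C]{AL}. Deng \cite{Deng} recently improved it to $o(t^{-1/2})$ on the standard torus. To our knowledge no gain in the exponent was known for any of the three classes in Theorem~\ref{thm:decay}.

Better exponents are known under regularity or growth conditions. A damping which vanishes like $x^\beta$ at the edge of a strip gives $t^{-(\beta+2)/(\beta+3)}$ \cite{K19,DK}, and the shape of the damped region can improve this \cite{Sun,DKP}. Kleinhenz \cite{K22} obtained the rate of Theorem~\ref{thm:decay}(a) on the torus for sums of squares of sufficiently regular functions of $x$.

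Rates slower than $t^{-2/3}$ were found by Kleinhenz and Wang \cite{KW} for \emph{unbounded} dampings. For bounded ones the slowest known example was still the constant damping on a strip, studied by Nonnenmacher \cite[Appendix B]{AL} and Stahn. Stahn asked in \cite[Section 1.3]{Stahn} whether a bounded damping on a partially rectangular domain can be strictly slower. Theorem~\ref{thm:slow} shows that this happens on the square. If $b$ is continuous, so is the example.

\subsection{From waves to stationary waves}
For real $s$ let
\[
H=-\Delta-s^2,\qquad P(s)=H+2isa:\ H^2\cap H^1_0(\Box)\to L^2(\Box).
\]
If $a\neq0$, then $P(s)$ is invertible. This is clear for $s=0$. Otherwise $P(s)u=0$ implies $au=0$, so $u$ is a trigonometric polynomial vanishing on a set of positive measure. Hence $u=0$ and the Fredholm alternative applies. In Section~\ref{sec:time} we deduce our main results from the following two theorems.

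\begin{Theorem}\label{thm:upper}
In the cases \textup{(a)}, \textup{(b)} and \textup{(c)} of Theorem~\ref{thm:decay} we have, respectively,
\[
\norm{P(s)^{-1}}\lesssim s^{1/2},\qquad \norm{P(s)^{-1}}\lesssim s^{2/3},\qquad \norm{P(s)^{-1}}\lesssim s^{1-\delta}.
\]
Here $\delta>0$ depends only on the open set.
\end{Theorem}

\begin{Theorem}\label{thm:lower}
For $b$ and $S$ as in Theorem~\ref{thm:slow} there is an arbitrarily small continuous $b_1\geq0$, vanishing outside $\overline S$, such that $a=b+b_1$ has the following property. For every $\beta<7/12$ there is a sequence $s_j\to\infty$ with $s_{j+1}/s_j$ bounded and $\norm{P(s_j)^{-1}}\geq s_j^\beta$.
\end{Theorem}

\section{Notations and conventions}
By complex conjugation it is enough to consider $s>0$, and we take $s$ large. Norms without a subscript are $L^2$ norms or operator norms on $L^2$. The letters $c$ and $C$ denote small and large positive constants which are independent of the frequency and may change at each occurrence. We write $X\lesssim Y$ if $X\le CY$ for large values of the parameter, and $X\approx Y$ if also $Y\lesssim X$. A quantity is $O(s^{-\infty})$ if it is $O(s^{-N})$ for all $N$.

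\section{Proof of Theorem \ref{thm:upper}}
In each case we reduce the problem to an ordinary differential equation whose right-hand side lives where the solution is small. We begin with a lemma about such equations. A qualitative argument of this kind, for a weak limit, is the last step in Deng's resolvent estimate \cite[Section 6]{Deng}.

Throughout the section $P(s)u=f$, $\norm u=1$ and $\norm f=\varepsilon$, and we look for a lower bound on $\varepsilon$. We may assume that $\varepsilon$ is small. Put $g=-2isau$. The imaginary part of $\int f\bar u$ gives
\begin{equation}\label{eq:basic}
Hu=f+g,\qquad \int\abs{gu}=2s\int a\abs u^2\le\varepsilon,\qquad \norm g^2\le Cs\varepsilon .
\end{equation}

\subsection{A one dimensional lemma}
\begin{Lemma}\label{lem:ode}
Let $I$ be a compact interval and let $I_0\subset I$ have positive measure. Let $\lambda\in\R$, and let $V\in H^2(I)$ satisfy Dirichlet or periodic boundary conditions and
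\[
-V''-\lambda V=f+g,\qquad \norm V=1,\qquad \abs{gV}\le\varphi_1+\varphi_2 .
\]
Then, with $G=1+\norm g$ and a constant $c>0$ depending only on $I$ and $I_0$,
\[
\norm V_{L^2(I_0)}+\norm f+G^2\norm{\varphi_1}_{L^1}+G\norm{\varphi_2}\geq c .
\]
\end{Lemma}
\begin{proof}
If $\lambda\le-1$, testing with $\overline V$ gives $1\le\norm f+\norm{gV}_{L^1}$, which suffices. Let $\lambda>-1$. Passing to the real or imaginary part, we assume that $V,f,g$ are real and $\norm V\geq1/2$.

Put $\kappa=\max(1,\lambda)^{1/2}$ and $Z=(\kappa V,V')$. Let $M=\max\abs Z=\abs{Z(x_0)}$, so that $M\geq c\kappa$. Let $V_0$ solve the homogeneous equation with the same data at $x_0$, and put $Z_0=(\kappa V_0,V_0')$. In these coordinates the fundamental matrix and its inverse are bounded on $I$, uniformly in $\lambda$. Hence $\abs{Z_0}\geq4c_1M$ on $I$ for some $c_1>0$. Let $J$ be the largest interval of the form $I\cap[x_0-r,x_0+r]$ with $\int_J\abs{f+g}\le c_0M$. For small $c_0$, Duhamel's formula gives $\abs{Z-Z_0}\le c_1M$ on $J$.

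The set $\{x\in J:\kappa\abs{V_0}\le2c_1M\}$ consists of at most $C\kappa$ intervals. On it $\abs{V'}\geq c_1M$, and on the rest of $J$ we have $\kappa\abs V\geq c_1M$. Therefore
\begin{equation}\label{eq:sublevel}
\abs{\{x\in J:\abs V\le t\}}\le Ct\kappa/M\le Ct\qquad(t>0).
\end{equation}
If $J=I$, this implies $\norm V_{L^2(I_0)}\geq c$. Otherwise $\int_J\abs{f+g}=c_0M\geq c$. By \eqref{eq:sublevel} the integral of $V^{-2}$ over $J\cap\{\abs V>t\}$ is at most $C/t$. Splitting $J$ at the level $\abs V=t$, we obtain
\[
c\le \norm f+Gt^{1/2}+t^{-1}\norm{\varphi_1}_{L^1}+t^{-1/2}\norm{\varphi_2}.
\]
Now take $t=c^2/(4G^2)$.
\end{proof}

\subsection{Separation of variables: cases (a) and (b)}
Let $u_n,f_n,g_n$ be the coefficients of $u,f,g$ with respect to $e_n(y)=\sqrt{2/\pi}\sin ny$. Then $-u_n''-(s^2-n^2)u_n=f_n+g_n$.

In case (a) the modes decouple, so we may assume $u=u_ne_n$. Let $I_0$ be a set of positive measure on which $a$ is bounded below. Lemma~\ref{lem:ode} with $\varphi_2=0$ and \eqref{eq:basic} give $(1+s\varepsilon)\varepsilon\geq c$. Hence $\varepsilon\geq cs^{-1/2}$.

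In case (b) let $I_0\times(0,\pi)$ be the strip and let $n_0$ be an integer nearest to $s$. For $n\neq n_0$ we have $\abs{s^2-n^2}\geq s/2$, and
\[
\norm{u_n}_{L^\infty}\le C\norm{u_n}_{L^2(I_0)}+Cs^{-1/2}\norm{f_n+g_n}.
\]
For $n<s$ this follows from Duhamel's formula, since homogeneous solutions are bounded by their $L^2(I_0)$ norm. For $n>s$, testing with $\bar u_n$ bounds $\norm{u_n'}$ by the last term. Summing the squares and using \eqref{eq:basic}, we find that $w=u-u_{n_0}e_{n_0}$ satisfies
\[
\sup_x\norm{w(x,\cdot)}^2\le C\varepsilon .
\]
In particular $\norm{u_{n_0}}\geq1/2$. Moreover
\[
\abs{g_{n_0}u_{n_0}}(x)=\Big|\int g\,(u-w)\,dy\Big|\le\int\abs{gu}\,dy+C\varepsilon^{1/2}\norm{g(x,\cdot)}=:\varphi_1+\varphi_2 .
\]
Here $\norm{\varphi_1}_{L^1}\le\varepsilon$ and $\norm{\varphi_2}\le Cs^{1/2}\varepsilon$. Lemma~\ref{lem:ode} yields
\[
(1+s\varepsilon)\varepsilon+(1+s\varepsilon)^{1/2}s^{1/2}\varepsilon\geq c,
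\]
and therefore $\varepsilon\geq cs^{-2/3}$.

\subsection{Finitely many directions: case (c)}
Extend $u,f,g$ oddly and $a$ evenly to $\T^2=(\R/2\pi\Z)^2$. We do not use the symmetry, so the argument also proves the resolvent bound on $\T^2$. Assume $\varepsilon\le s^{\delta-1}$, where $\delta\le1/4$ will be fixed below.

We first group the frequencies into clusters, in the spirit of Jaffard \cite{Jaffard}. Choose a smooth $\chi\geq0$ with mean one, supported in the given open set. Choose $R\geq1$ such that its Fourier coefficients satisfy $\sum_{\abs\xi>R}\abs{\hat\chi(\xi)}\le1/2$. Let $\zeta$ run through the primitive vectors of $\Z^2$ with $\abs\zeta\le R$, and let $J$ be their number. Let $n_\zeta$ be an integer nearest to $s\abs\zeta$, and put
\[
\Lambda=\{\xi\in\Z^2:\big|\abs\xi^2-s^2\big|\le s^{1/4}\},\qquad \Gamma_\zeta=\{\xi\in\Lambda:\xi\cdot\zeta=n_\zeta\}.
\]
The set $\Gamma_\zeta$ lies within $Cs^{1/2}$ of $s\zeta/\abs\zeta$, so these sets are disjoint. We need two more facts.

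First, if two distinct points $\xi,\xi'\in\Lambda$ have distance at most $R$, then $\xi$ lies in some $\Gamma_\zeta$. Indeed, the component of $\xi$ along $\xi-\xi'$ is $O(s^{1/4})$. Hence $\xi\cdot\zeta=s\abs\zeta+O(s^{-1/2})$ for one of the two primitive vectors orthogonal to $\xi-\xi'$.

Second, $\Gamma_\zeta$ has distance at least $cs^{1/2}$ from $\Lambda\setminus\Gamma_\zeta$. To see this, take a point of each set, at distance at most $s^{1/2}$. The squares of their components along $\zeta$ differ by at least $cs$. The same then holds for the orthogonal components, and these are $O(s^{1/2})$.

Let $u_\Lambda$ and $U_\zeta$ be the parts of $u$ with frequencies in $\Lambda$ and $\Gamma_\zeta$. Put $U=\sum U_\zeta$ and $w=u_\Lambda-U$. By \eqref{eq:basic}, $\norm{u-u_\Lambda}\le Cs^{-1/8}$. The two facts give
\[
\tfrac12\norm w^2\le\int\chi\abs w^2=\int\chi u_\Lambda\bar w+O(s^{-\infty})\norm w\le Cs^{-1/8}\norm w .
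\]
Thus
\begin{equation}\label{eq:U}
\norm{u-U}+\norm{\sqrt a\,U}\le Cs^{-1/8}.
\end{equation}

To separate the $U_\zeta$ we use the Tur\'an--Nazarov inequality \cite{Nazarov}, which Shin \cite{Shin} applied to dampings depending on one variable. It states that a linear combination $Q$ of $J$ exponentials $e^{i\omega t}$, $\omega\in\R$, satisfies $\sup_{[0,1]}\abs Q\le(C/\abs F)^{J-1}\sup_F\abs Q$ for every measurable $F\subset[0,1]$ of positive measure.

Choose $\theta\in\R^2$ such that the numbers $\omega_\zeta=\theta\cdot\zeta/\abs\zeta$ are distinct. For $z\in\T^2$ and $t\in[0,1]$ put
\[
Q_z(t)=\sum_\zeta U_\zeta(z)e^{i\omega_\zeta t},\qquad a_z(t)=a(z+t\theta/s),\qquad \bar a(z)=\int_0^1a_z\,dt .
\]
Since the $\omega_\zeta$ are fixed, $\sup\abs{Q_z}\geq c\abs{U_\zeta(z)}$. Hence $\abs{Q_z}\geq c\,\bar a(z)^{J-1}\abs{U_\zeta(z)}$ outside a set of measure $\bar a(z)/(2\norm a_{L^\infty})$. By Plancherel's theorem,
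\begin{equation}\label{eq:shift}
\norm{U_\zeta(\cdot+t\theta/s)-e^{i\omega_\zeta t}U_\zeta}\le Cs^{-1/2}.
\end{equation}
Together with \eqref{eq:U} this gives
\[
c\int\bar a^{2J-1}\abs{U_\zeta}^2dz\le\iint a_z\abs{Q_z}^2\,dt\,dz\le Cs^{-1/4}.
\]
H\"older's inequality yields $\int\bar a\abs{U_\zeta}^2\le Cs^{-1/(8J)}$. Using \eqref{eq:shift} again, we conclude that $\norm{\sqrt a\,U_\zeta}\le Cs^{-1/(16J)}$.

Now fix $\zeta$ with $\norm{U_\zeta}\geq c$, and let
\[
\Pi u(z)=\frac1{2\pi}\int_0^{2\pi}u(z+t\zeta)e^{-in_\zeta t}\,dt
\]
be the projection onto all frequencies with $\xi\cdot\zeta=n_\zeta$. Then $\norm{\Pi u-U_\zeta}\le Cs^{-1/8}$. Since $\abs{\Pi u}$ is constant in the direction $\zeta$,
\[
\int\abs{\Pi g}\abs{\Pi u}\le\int\abs g\abs{\Pi u}\le2s\norm{\sqrt a\,u}\norm{\sqrt a\,\Pi u}\le Cs^{\delta/2-1/(16J)} .
\]
Let $V$ be the restriction of $\Pi u$ to a closed geodesic orthogonal to $\zeta$, parametrized by arc length. It is periodic and solves $-V''-(s^2-n_\zeta^2/\abs\zeta^2)V=\Pi f+\Pi g$. A function which is constant in the direction $\zeta$ has the same mean over this geodesic as over $\T^2$. Also $\norm V_{L^2(I_0)}\le C\norm{\sqrt a\,\Pi u}$ for a fixed interval $I_0$, because $a$ is bounded below on a small rectangle parallel to $\zeta$. Lemma~\ref{lem:ode} gives
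\[
c\le s^{-1/(16J)}+\varepsilon+s^{3\delta/2-1/(16J)} .
\]
For $\delta=1/(25J)$ and large $s$ this is impossible. Theorem~\ref{thm:upper} is proved.

\section{Proof of Theorem \ref{thm:lower}}
We construct a function $u$ first and read off the damping from it. The quantity to be made small is
\[
\J(u)=\int\abs u\abs{Hu}+s^{-1}\abs{Hu}^2 .
\]
If we cut off a bouncing ball wave in a layer of width $\ell$ at a vertical nodal line, the two terms have the sizes $\ell$ and $1/(s\ell)$. The choice $\ell=s^{-1/2}$ corresponds to the example of Nonnenmacher and Stahn. We take the wider layer $\ell=s^{-5/12}$. To reduce the first term we add an exact solution of $Hh=0$ which cancels the wave where the source is located (Sections~\ref{sec:source}--\ref{sec:cancel}). This solution is then cut off along horizontal nodal curves (Section~\ref{sec:cutoff}).

\subsection{From quasimodes to a damping}
\begin{Proposition}\label{prop:quasi}
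There is an absolute constant $C_0$ with the following property. Let $L$ be a large integer, and let $K$ be odd and large in terms of $L$. Then there are $s\in[K^{12L},2K^{12L}]$ and a nonzero $u\in H^2\cap H^1_0(\R\times(0,\pi))$, supported in a strip of width $C(L)/K$, with
\[
\J(u)\le K^{C_0-7L}\norm u^2 .
\]
\end{Proposition}

\begin{proof}[Proof of Theorem~\ref{thm:lower}, assuming the proposition]
Since $\J$ is continuous on $H^2$, we may increase $C_0$ and assume that $u$ is smooth up to the boundary. Put
\[
a_u=\frac1K\,\frac{\abs{Hu}}{\abs{Hu}+s\abs u+\tau}.
\]
This function is continuous, and for small $\tau>0$
\[
\int_{a_u>0}\frac{\abs{Hu}^2}{sa_u}+s\int a_u\abs u^2\le3K\J(u).
\]
Translate $u$ into $S$, and let $a$ be any damping equal to $a_u$ on the strip which supports $u$. Then $P(s)u$ vanishes where $a$ does, and $\int_{a>0}\abs{P(s)u}^2/a\le CsK\J(u)$. Let $P(s)^*z=u$. As in \eqref{eq:basic}, $2s\norm{\sqrt a\,z}^2\le\norm{P(s)^{-1}}\norm u^2$. Hence
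\[
\norm u^4=\abs{\langle P(s)u,z\rangle}^2\le CK\J(u)\norm{P(s)^{-1}}\norm u^2,
\]
so that $\norm{P(s)^{-1}}\geq cK^{7L-C_0-1}$.

Now use all large $L$ and all $K=3^j$ with $j\geq j(L)$. If the numbers $j(L)\geq L$ are large enough, the corresponding strips fit disjointly into $S$. Let $b_1$ be the sum of the functions $a_u$. Since $a_u\le1/K$, the sum converges uniformly and is as small as we like. Given $\beta<7/12$, fix $L$ with $7L-C_0-1>12L\beta$ and take the frequencies which belong to this $L$.
\end{proof}

\subsection{Parameters and the source}\label{sec:source}
In the rest of this section $L$ is fixed and $K$ is odd and large. We write $X\lessapprox Y$ if $\abs X\le K^{C_*}Y$ with an \emph{absolute} constant $C_*$. A quantity is \emph{negligible} if it is $O(K^{-50L})$. Put
\[
\eta=10^{-3}L^{-2},\qquad m=100L/\eta,\qquad T=\lfloor K^{1-\eta}\rfloor .
\]
We also use numbers $\eta>\eta_{2L}>\dots>\eta_1>0$, chosen in this order, and then a positive integer $M$. None of them depends on $K$. Put $N_0=1$, $N_d=\lfloor K^{\eta_d}\rfloor$ and $N=N_{2L}$. Constants $C$ may depend on all these choices, but exponents written $C_L$ are determined by $L$ before the choices are made. We take $\eta_{2L}$ so small that each of the finitely many powers $N^{C_Lm}$ below is at most $K^{\eta/2}$. The other $\eta_d$ and $M$ are fixed in Lemma~\ref{lem:interpolation}.

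Set
\[
n=K^{12L},\quad D=\frac{\sqrt2\,\pi M}K,\quad k_0=\frac\pi D,\quad s^2=n^2+k_0^2,\quad \xi=\sqrt{2n}\,x .
\]
For $0<p<n$ the mode $\sin((n-p)y)$ has the horizontal wave number $k_p$ given by $k_p^2=k_0^2+2np-p^2$. Thus
\begin{equation}\label{eq:kp}
\sqrt{np}\le k_p\le2\sqrt{np},\qquad k_p-\sqrt{2np}\lessapprox K^{-6L}p^{3/2}.
\end{equation}
From now on $\Pi$ is the projection onto the modes $\sin jy$ with $j\le n$.

\subsubsection{The factor in $x$}
Let $\mathcal X$ be the set of all $x$ with
\[
\xi=2\pi M\Big(\theta K^{-2L-1}+\sum_{j=-2L}^{L-1}\nu_jK^j\Big),\qquad\theta\in[0,1],\quad\nu_j\in\{0,\dots,T\}.
\]
Let $\gamma$ be the probability density of $x$ when $\theta$ and the digits $\nu_j$ are independent, $\theta$ is uniform, and each digit has the law
\[
w(\nu)=c_TT^{-1}(\nu/T)^{200L}(1-\nu/T)^{200L},\qquad c_T\approx1 .
\]
Then $\mathcal X\subset[0,K^{-5L}]$ and $\gamma\le(C/T)^{3L}K^{8L+1}\lessapprox K^{5L}$. On $\mathcal X$ define
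\[
X_l=2\pi MK^{-l}\Big(\theta K^{-2L-1}+\sum_{j<l}\nu_jK^j\Big)\qquad(-2L\le l\le L).
\]
We have $\xi=K^LX_L$ and $0\le X_l\le CK^{-\eta}$, as well as
\begin{equation}\label{eq:digits}
K^{l-j}X_l\equiv X_j \bmod 2\pi M\quad(j\le l),\qquad 2\pi M\,\frac{\nu_j}K=X_{j+1}-\frac{X_j}K .
\end{equation}

\subsubsection{The factor in $y$}
Let $\Pol$ be the set of integer polynomials $p(z)=\sum_{j=1}^{4L}p_jz^j$ with $\abs{p_j}\le N_{\lceil j/2\rceil}$. It has at most $N^{C_L}$ elements. We identify $p$ with the integer $p(K)$, which determines it. Put
\[
\phi_d(Y)=\binom{2N_d}{N_d}^{-1}\Big(2\cos\frac Y2\Big)^{2N_d},\qquad
\phi(y)=\prod_{j=1}^{4L}\phi_{\lceil j/2\rceil}(K^jy)=\sum_{p\in\Pol}\hat\phi_pe^{-ipy}.
\]
Then $\hat\phi_0=1$ and $0\le\hat\phi_p\le1$. Let $Y_j\in(-\pi,\pi]$ be the residue of $K^jy$ modulo $2\pi$. Outside the set
\[
\mathcal Y=\{y\in\R/2\pi\Z:\abs{Y_j}\le N_{\lceil j/2\rceil}^{-1/3}\text{ for }1\le j\le4L\}
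\]
we have $\phi=O(K^{-\infty})$. Let $\W=\mathcal X\times\mathcal Y$. A star denotes the image of a set or function under the half turn $(x,y)\mapsto(-D-x,\pi-y)$.

\subsubsection{The source and its field}
The source is $g_1=\gamma(x)\phi(y)\sin ny$. It satisfies
\begin{equation}\label{eq:g1}
\norm{g_1}_{L^1}\le C,\qquad \norm{g_1}^2\lessapprox K^{5L}.
\end{equation}
For $p\in\Pol$ with $p\geq0$ put
\[
r_p(x)=\int_{-\infty}^x\frac{\sin k_p(x-x')}{k_p}\gamma(x')\,dx',\qquad R=\sum_{p\geq0}\hat\phi_pr_p(x)e^{-ipy}.
\]
Then $r=\Im(e^{iny}R)$ vanishes for $x<0$ and solves $Hr=-\Pi g_1$.

\subsection{The field on the set $\W$}
Let $\Pol_0=\{0\}$. For $1\le d\le2L$ let $\Pol_d$ consist of the positive $p\in\Pol$ of degree $2d$. For $p\in\Pol_d$ expand at infinity:
\[
\sqrt{p(z)}=\sum_{j\geq-d}\rho_j(p)z^{-j},\qquad\rho_{-d}=\sqrt{p_{2d}} .
\]
We put $\rho_j(p)=0$ for $j<-d$, and $\rho_j(0)=0$. Cauchy's estimate on $\abs z=4N_d$ and the integrality of the Taylor coefficients of $\sqrt{1+4z}$ give
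\begin{equation}\label{eq:rho}
\abs{\rho_j}\le(4N_d)^{j+d+1},\qquad\rho_j\in\sqrt{p_{2d}}\,(4p_{2d})^{-j-d}\,\Z .
\end{equation}
If $l\le L$ and $M\rho_j\in\Z$ for all $j<l$, then by \eqref{eq:digits}
\begin{equation}\label{eq:phase}
e^{i\sqrt pK^lX_l}=\exp\Big(i\sum_{j<l}\rho_jX_j\Big)\exp\Big(iX_l\sum_{j\geq l}\rho_jK^{l-j}\Big).
\end{equation}
For $p\in\Pol_d$ and $0\le l\le L+1$ we define on $\W$
\[
E^\pm_{p,l}=e^{-ipy}\exp\Big(\pm i\sum_{j<l}\rho_j(p)X_j\Big).
\]
A \emph{term of type $(d,l)$}, where $0\le l\le L$, is a function $E^\pm_{p,l}\,q(X_l,\dots,X_L)$ with $p\in\Pol_d$ and a polynomial $q$ of degree at most $m$. Its \emph{weight} is
\[
K^{d+L-l}\abs q_1,
\]
where $\abs q_1$ is the sum of the moduli of the coefficients. A term of type $(d,l)$ is bounded by $K^{-d}$ times its weight.

Two simplifications will be used repeatedly. Truncating a polynomial $q$ in the $X_j$ at degree $m$ changes it by $\abs q_1$ times a negligible amount. If $\abs\kappa\le CN^{C_L}$ and $\abs X\le CK^{-\eta}$, then $e^{i\kappa X}$ differs negligibly from its Taylor polynomial of degree $m$ in $X$, whose norm is at most $CN^{C_Lm}$.

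\begin{Lemma}\label{lem:terms}
On $\W$, each of the functions $k_0^{-1}\sin k_0x$ and $R$ is a sum of terms of total weight $\lessapprox K^{-5L}$, up to an error $\lessapprox K^{-7L}$.
\end{Lemma}
\begin{proof}
For $\abs x\le K^{-5L}$ we have $k_0^{-1}\sin k_0x-x\lessapprox K^{-15L}$. The function $x=(2n)^{-1/2}K^LX_L$ is a term of type $(0,L)$ and weight at most $K^{-5L}$. This proves the first assertion.

Since $\Pol$ has fewer than $K$ elements, it remains to treat each $r_pe^{-ipy}$. Let $\mu$ be the law of $\xi$. By \eqref{eq:kp} we may replace $r_p$, for $p>0$ and $p=0$ respectively, by
\begin{equation}\label{eq:rp}
\frac1{k_p}\Im\int_{\xi'<\xi}e^{i\sqrt p(\xi-\xi')}d\mu(\xi')\qquad\text{and}\qquad\frac1{\sqrt{2n}}\int_{\xi'<\xi}(\xi-\xi')\,d\mu(\xi').
\end{equation}
The points $\xi'$ which share the digits $\nu_0,\dots,\nu_{L-1}$ with $\xi$ have measure at most $(C/T)^L$, and they contribute $\lessapprox K^{-7L}$. We sort the other points by the highest index $l\in\{0,\dots,L-1\}$ at which the digits differ.

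Let $p>0$, and let $\beta_j\in(-\pi,\pi]$ be the residue of $2\pi M\sqrt pK^j$. The part of the first integral which belongs to $l$ is
\[
S_l=\Omega_l\,e^{i\sqrt pK^lX_l}\,\Sigma_l(\nu_l)\prod_{j>l}w(\nu_j),\qquad
\Sigma_j(\nu)=\sum_{0\le\nu'<\nu}w(\nu')e^{i\beta_j(\nu-\nu')}.
\]
The constant $\Omega_l$ comes from the lower digits of $\xi'$. It satisfies $\abs{\Omega_l}\le\prod_{j<l}\abs{\Sigma_j(T)}$, and each factor is at most one.

We define an index $j_p\geq-2L$ such that
\begin{equation}\label{eq:bad}
\abs{\beta_{j_p}}\geq K^{-1/2}\quad\text{if }j_p<L .
\end{equation}
If $p$ has odd degree $2d-1$, put $j_p=-d$. Then \eqref{eq:bad} holds because $1/(2K)\le pK^{-2d}\le2N/K$. If $p\in\Pol_d$, let $j_p$ be the first $j$ with $M\rho_j\notin\Z$, or $\infty$ if there is none. For $j\le\min(j_p,L-1)$ we have
\begin{equation}\label{eq:beta}
\beta_j\equiv2\pi M\rho_j+O(N^{C_L}/K)\mod2\pi .
\end{equation}
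By \eqref{eq:rho}, $(M\rho_j)^2$ is rational, with numerator and denominator at most $CN^{C_L}$. So $M\rho_j$ is either an integer or at distance at least $cN^{-C_L}$ from $\Z$. This proves \eqref{eq:bad}.

Suppose $j=j_p<L$, and write $\omega=e^{i\beta_j}$. Then $\Sigma_j(\nu+1)=\omega(\Sigma_j(\nu)+w(\nu))$. With the forward difference $\partial$ this gives
\[
\Sigma_j(\nu)=W(\nu)-\omega^\nu W(0),\qquad W=\omega\sum_{k=0}^{400L}\frac{(-\partial)^kw}{(1-\omega)^{k+1}} .
\]
At $\nu=0$ and $\nu=T$ we have $\abs{\partial^kw}\le CT^{-1-\max(k,200L)}$. Since $T\abs{1-\omega}\geq K^{1/4}$, both $W(0)$ and $W(T)$ are negligible. Hence $S_l$ is negligible for $l>j_p$. This disposes of all $p$ of odd degree.

Let $p\in\Pol_d$ and $l\le j_p$. As a polynomial in $\nu/K$, $w$ satisfies
\[
\abs w_1\le CK^{-1+(400L+1)\eta}.
\]
Up to a negligible error, $\Sigma_l$ is a polynomial in $\nu/K$ of norm at most $CN^{C_Lm}K\abs w_1$. For $l=j_p$ we take $W$. For $l<j_p$ we have $\abs{K\beta_l}\le CN^{C_L}$ by \eqref{eq:beta}, so we can expand the exponential and sum the powers of $\nu'/K$. By \eqref{eq:digits} and \eqref{eq:phase}, both $e^{-ipy}S_l$ and $e^{-ipy}\overline{S_l}$ are therefore terms of type $(d,l)$, up to negligible errors. They have
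\[
\abs q_1\le CN^{C_Lm}K\abs w_1^{L-l}\le K^{l+2-L}.
\]
After division by $k_p\geq K^{6L+d}/2$ their weight is at most $2K^{2-6L}$.

For $p=0$ the part of the second integral in \eqref{eq:rp} which belongs to $l$ is
\[
K^{l+1}\prod_{j>l}w(\nu_j)\sum_{0\le\nu'<\nu_l}w(\nu')\big(X_{l+1}-2\pi M\nu'/K-\Omega_l'\big),
\]
with a constant $\Omega_l'\in[0,1]$. Up to a negligible error this is a term of type $(0,l)$ with $\abs q_1\le K^{2l+3-L}$. After division by $\sqrt{2n}$ its weight is at most $K^{l+3-6L}\le K^{2-5L}$.
\end{proof}

\subsection{Cancelling the field by a free wave}\label{sec:cancel}
The next lemma is the main step. It removes the variable $X_l$ from the polynomial factor of a term, at the price of raising $d$ by one.

\begin{Lemma}\label{lem:interpolation}
The numbers $\eta_d$ and $M$ can be chosen so that the following holds. Let $0\le d<2L$, $p\in\Pol_d$, $0\le l\le L$ and $0\le k\le m$, and fix a sign. Then there are polynomials $p'\in\Pol_{d+1}$ with $M\rho_j(p')\in\Z$ for $j\le100L$, and coefficients with $\sum\abs{c_{p'}}\le N$, such that
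\begin{align}
E^\pm_{p,l}X_l^k-\sum c_{p'}E^+_{p',l+1}&\quad\text{is negligible on }\W,\label{eq:near}\\
\sum c_{p'}e^{i(\sqrt{p'}\xi-p'y)}&\quad\text{is negligible on }\W^*.\label{eq:far}
\end{align}
\end{Lemma}
\begin{proof}
For $\alpha\in\C$ and $t\in\C\setminus\{0\}$ let
\[
p'(z)=p(z)+\alpha z^{2d+1}+t^2z^{2d+2},
\]
and let $\rho_j'$ be the coefficient of $z^{-j}$ in the square root with leading term $tz^{d+1}$. For $j\le100L$ it is a polynomial in $\alpha,t,t^{-1}$ of degree at most $C_L$. Consider the vectors
\begin{gather*}
v=\big(\alpha,t^2,(\rho_j')_{-2L\le j\le l}\big),\qquad \tilde v=\big(\alpha,t^2,(\rho_j')_{-2L\le j\le100L}\big),\\
v_0(\kappa)=\big(0,0,(\pm\rho_j(p))_{-2L\le j<l},\kappa\big).
\end{gather*}

\emph{Step 1: for every $\kappa\in\C$, $v_0(\kappa)$ is a limit of vectors $v$.} If $p=0$, then $\rho_j'=\binom{1/2}{j+1}\alpha^{j+1}t^{-2j-1}$ for $j\geq-1$. With $t=\tau^{l+1}$ and $\alpha=\beta\tau^{2l+1}$ this equals $\binom{1/2}{j+1}\beta^{j+1}\tau^{l-j}$. Choose $\beta$ suitably and let $\tau\to0$.

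If $d\geq1$, let
\[
B(z)=(1+\tau z)^2+\beta\tau^{l+d},
\]
and let $\tilde p$ be the Taylor polynomial of degree $2d$ of $p/B$ at $z=0$. Then $B\tilde p$ has the form $p'$. As $\tau\to0$ we have $\tilde p\to p$ and $\alpha,t\to0$. In the expansion
\[
\sqrt B=1+\tau z+\sum_{j\geq1}\Big(\frac{(-1)^{j-1}}2\beta\tau^{l+d}+O(\tau^{2(l+d)})\Big)(\tau z)^{-j}
\]
the coefficients down to $z^{-l-d}$ converge to those of $1+\beta'z^{-l-d}$, where $\beta'=(-1)^{l+d-1}\beta/2$. Choose the sign of $t$ so that $\sqrt{p'}=\pm\sqrt B\sqrt{\tilde p}$. Then $\rho_j'\to\pm\rho_j(p)$ for $j<l$, and $\rho_l'\to\pm(\rho_l(p)+\beta'\sqrt{p_{2d}})$. The last limit can be any number.

\emph{Step 2: the coefficients.} Let $m'=\lceil200L/\eta_{d+1}\rceil\geq m$, and let $(\alpha,t)$ run through a grid $\{1,\dots,J_d\}^2$. We require
\begin{equation}\label{eq:moments}
\sum c_{p'}Q(v)=(-i\partial_\kappa)^kQ(v_0(\kappa))\big|_{\kappa=0},\qquad\sum(-1)^{\alpha+t}c_{p'}\tilde Q(\tilde v)=0
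\end{equation}
for all polynomials $Q,\tilde Q$ of degree at most $m'$. This linear system is solvable provided that $Q(v_0(\kappa))\equiv0$ whenever $Q(v)+(-1)^{\alpha+t}\tilde Q(\tilde v)$ vanishes on the grid. In that case the Laurent polynomials $Q(v)\pm\tilde Q(\tilde v)$ each vanish on a subgrid with fixed parities. If $J_d$ is large in terms of $L$ and $m'$, both vanish identically. So $Q(v)\equiv0$, and Step 1 gives $Q(v_0(\kappa))\equiv0$.

In the monomial basis the matrix of \eqref{eq:moments} has rational entries whose denominators are bounded independently of $K$, by \eqref{eq:rho}. Its nonzero minors are thus bounded below. The entries and the right-hand side are bounded by a constant times a power of $N_d$. Cramer's rule gives a solution with $\sum\abs{c_{p'}}\le CN_d^{C'}$, where $C'$ depends only on $L$ and $\eta_{d+1}$. For $d\geq1$ we choose $\eta_d$ so small that this is at most $N$; for $d=0$ there is nothing to choose. Once all $J_d$ are fixed, we put $M=(2J!)^{204L}$ with $J=\max J_d$. Then $M\rho_j'\in\Z$ for $j\le100L$.

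\emph{Step 3: Taylor's formula.} On $\W$ put $Z=(-Y_{2d+1},-Y_{2d+2},(X_j)_{j\le l})$. Then
\[
E^+_{p',l+1}=e^{-ipy}e^{iv\cdot Z},\qquad E^\pm_{p,l}X_l^k=e^{-ipy}(-i\partial_\kappa)^ke^{iv_0(\kappa)\cdot Z}\big|_{\kappa=0}.
\]
The numbers $\abs{v\cdot Z}$, $\abs{v_0(0)\cdot Z}$ and $X_l$ are at most $CN_{d+1}^{-1/3}$. Apply the first identity in \eqref{eq:moments} to the Taylor polynomial of degree $m'$ of $v\mapsto e^{iv\cdot Z}$. The remainders add up to at most $CNN_{d+1}^{-m'/3}$, which is negligible. This proves \eqref{eq:near}.

Since $\sqrt{2n}D=2\pi MK^{6L-1}$, at a point of $\W^*$ each number $K^{-j}\xi$ with $j\geq-2L$ is within $CK^{-\eta}$ of $2\pi M\Z$. In $\sqrt{p'}\xi=\sum\rho_j'K^{-j}\xi$ the indices $j>100L$ contribute $O(K^{-60L})$. As $K$ is odd, it follows that
\[
e^{i(\sqrt{p'}\xi-p'y)}=e^{-ipy}(-1)^{\alpha+t}e^{i\tilde v\cdot\tilde Z}+O(K^{-60L}),
\]
where $\tilde Z$ is independent of $(\alpha,t)$ and $|\tilde v\cdot\tilde Z|\le CN_{d+1}^{-1/3}$. The second identity in \eqref{eq:moments} now gives \eqref{eq:far}.
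\end{proof}

By a \emph{free wave} we mean a real solution of $Hh=0$ of the form
\[
h=\sum_{0<p<n}h_p(x)\sin((n-p)y).
\]
Its \emph{size} is $\sum\sqrt p\,\norm{h_p}_{L^\infty(\R)}$.

\begin{Lemma}\label{lem:wall}
Uniformly for $\lambda\in[0,1]$ there is a free wave $h$ of size $\lessapprox K^{-5L}$ with
\[
\frac{\sin k_0x}{k_0}\sin ny-\lambda r+h\lessapprox K^{-7L}\ \text{ on }\W,\qquad h\lessapprox K^{-7L}\ \text{ on }\W^* .
\]
\end{Lemma}
\begin{proof}
Write $\lambda R-k_0^{-1}\sin k_0x$ as in Lemma~\ref{lem:terms}. Take a term of type $(d,l)$ with $d<2L$, and apply \eqref{eq:near} to each of its monomials.

If $l<L$, we obtain terms of type $(d+1,l+1)$, and the weight grows at most by the factor $N$. If $l=L$, we obtain a combination of functions $E^+_{p',L+1}$. By \eqref{eq:phase},
\[
E^+_{p',L+1}=e^{i(\sqrt{p'}\xi-p'y)}+E^+_{p',L}\,e^{i\rho_L(p')X_L}\big(1-e^{i\sigma X_L}\big),
\]
where $\sigma=\sum_{j>L}\rho_j(p')K^{L-j}=O(N^{C_L}/K)$. We set the first summands aside. Their combination is negligible on $\W^*$ by \eqref{eq:far}. Up to a negligible error, the second summand is a term of type $(d+1,L)$ with $\abs q_1\le CN^{C_Lm}/K$.

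In both cases $d$ rises by one and the weight grows at most by the factor $K^\eta$. We do this for all terms and repeat. The total weight remains $\lessapprox K^{-5L}$, and after $2L$ rounds only terms with $d=2L$ are left. Their sum is $\lessapprox K^{-7L}$.

The summands which were set aside form a function $\sum b_pe^{i(\sqrt p\xi-py)}$ with
\[
\sum_{p\in\Pol_d}\abs{b_p}\lessapprox K^{-5L-d}\qquad(1\le d\le2L).
\]
By \eqref{eq:kp}, replacing $\sqrt p\,\xi$ by $k_px$ changes it for $\abs x\le1$ by an amount
\[
\lessapprox\max_{d\le2L}K^{-5L-d}K^{3d-6L}=K^{-7L}.
\]
Thus, up to errors $\lessapprox K^{-7L}$, the function $\sum b_pe^{ik_px}e^{-ipy}$ equals $\lambda R-k_0^{-1}\sin k_0x$ on $\W$ and zero on $\W^*$. Both sets are invariant under $y\mapsto-y$, and $R(x,-y)=\overline{R(x,y)}$. So the same is true with $b_pe^{ik_px}$ replaced by $h_p=\Re(b_pe^{ik_px})$. Multiply by $e^{iny}$ and take imaginary parts.
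\end{proof}

With $h$ from the lemma, put
\[
u_1=\frac{\sin k_0x}{k_0}\sin ny+(h-\lambda r)+(h-\lambda r)^* .
\]
Since $n$ is odd and $k_0D=\pi$, we have $u_1^*=u_1$. Moreover $r^*=0$ for $x\geq-D$. Hence $u_1\lessapprox K^{-7L}$ on $\W$, and by \eqref{eq:g1}
\begin{equation}\label{eq:u1}
Hu_1=\lambda\Pi(g_1+g_1^*),\qquad\int\abs{u_1}\abs{g_1}+s^{-1}\abs{g_1}^2\lessapprox K^{-7L}.
\end{equation}

\subsection{Cutting off the free wave}\label{sec:cutoff}
For $x\geq K^{-5L}$ we have
\[
u_1=V(x)\sin ny+\tilde h,\qquad V=k_0^{-1}\sin k_0x-\lambda r_0,
\]
where $\tilde h$ is a free wave. As $\abs{r_p}\le1/k_p$, its size is at most $B=K^{C_1-5L}$, with an absolute constant $C_1\geq0$ and for all $\lambda$. We now choose $\lambda=1-k_0KB$, which lies in $[0,1]$ for large $L$. Then $V''+k_0^2V=0$ and $\abs{V-KB\sin k_0x}\le B$ in this region. In particular $KB/2\le V\le2KB$ on $I=[D/3,2D/3]$.

Let $\chi(x)$ decrease smoothly from $1$ to $0$ within $I$, with $\chi^{(j)}=O(K^j)$. Put
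\[
u_2=V\sin ny+\chi\tilde h,\qquad F=Hu_2=-2\chi'\partial_x\tilde h-\chi''\tilde h\lessapprox K^L .
\]
We shall replace $F$ by a source near the nodal set of $u_2$, using a sampling inequality of Marcinkiewicz--Zygmund type.

Fix $x\in I$. Since $|\tilde h|\le B$ and $|\partial_y\tilde h|\le nB$, the function $u_2(x,\cdot)$ has a unique zero $y_j$ within $C/(Kn)$ of each point $j\pi/n$, $0<j<n$. It depends continuously on $x$. Let $\vartheta=K^{-3L}$, and let $\omega_x$ be the union of the intervals $\abs{y-y_j}\le\vartheta/n$. Then $\abs{\omega_x}\le2\vartheta$ and $u_2\lessapprox K^{-8L}$ on $\omega_x$.

Let $\Pi'$ be the projection onto the sine polynomials of degree less than $n$. Such a polynomial $Q$ satisfies $\norm Q^2=\frac\pi n\sum_j\abs{Q(j\pi/n)}^2$. For $\abs t\le\vartheta/n$ the Cauchy--Schwarz inequality gives
\[
\frac\pi n\sum_j\abs{Q(y_j+t)-Q(j\pi/n)}^2\le\frac C{Kn^2}\norm{Q'}^2\le\frac CK\norm Q^2 .
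\]
Averaging over $t$, we get $\int_{\omega_x}\abs Q^2\geq c\vartheta\norm Q^2$. So the operator $G_x=\Pi'1_{\omega_x}\Pi'$ is at least $c\vartheta$ on the range of $\Pi'$. Define $g_2(x,\cdot)=1_{\omega_x}G_x^{-1}F(x,\cdot)$ for $x\in I$, and $g_2=0$ elsewhere. Then $\Pi'g_2=F$ and $\int\abs{g_2}^2dy=\langle G_x^{-1}F,F\rangle$. Consequently
\begin{equation}\label{eq:g2}
\int\abs{g_2}^2dy\lessapprox K^{5L},\qquad\int\abs{g_2}\,dy\lessapprox K^L,\qquad\int\abs{u_2}\abs{g_2}\,dy\lessapprox K^{-7L}.
\end{equation}

It remains to account for the $n$-th mode of $g_2$. Write $\Pi g_2=F+F_0(x)\sin ny$ and let $\Phi=\sum_p\tilde h_p^2$. Testing with $u_2$ gives
\[
\frac\pi2VF_0=\int g_2u_2\,dy+\frac\pi2\big(\chi\chi'\Phi'+\chi\chi''\Phi\big).
\]
Hence $F_0-\chi\chi'\Phi'/V\lessapprox K^{-2L}$. The function $\Psi=-\sum_p(\tilde h_p^2)'/(4k_p^2)$ satisfies
\[
\Psi''=\Phi',\qquad\abs{\Psi'}\le B^2,\qquad\abs\Psi\le K^{-6L}B^2 .
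\]
Thus $\psi=-\chi\chi'\Psi/V$ is supported in $I$, and
\[
\psi\lessapprox K^{-11L},\qquad F_1:=-\psi''-k_0^2\psi-F_0\lessapprox K^{-2L}.
\]
Finally let $\chi_1$ decrease smoothly from $1$ to $0$ within $[2D/3,D]$, with $\chi_1^{(j)}=O(K^j)$. For $x\geq K^{-5L}$ put
\[
u_3=(\chi_1V+\psi)\sin ny+\chi\tilde h,\qquad g_3=g_2+\big(F_1-2\chi_1'V'-\chi_1''V\big)\sin ny .
\]
Then $Hu_3=\Pi g_3$. We have $u_3\lessapprox K^{-5L}$ and $g_3-g_2\lessapprox K^{-2L}$, and on $I$ we have $u_3-u_2\lessapprox K^{-11L}$. Together with \eqref{eq:g2} this gives
\begin{equation}\label{eq:u3}
\int\abs{u_3}\abs{g_3}+s^{-1}\abs{g_3}^2\lessapprox K^{-7L}.
\end{equation}

\subsection{Conclusion}
Let $u_4$ equal $u_1$ for $-4D/3\le x\le D/3$, $u_3$ to the right of this range, and $u_3^*$ to the left of it. Let $g=\lambda(g_1+g_1^*)+g_3+g_3^*$. Both functions are supported in $-2D\le x\le D$. We have $u_4=\Pi u_4\in H^2\cap H^1_0$ and $Hu_4=\Pi g$. By \eqref{eq:u1} and \eqref{eq:u3},
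\[
\int\abs{u_4}\abs g+s^{-1}\abs g^2\lessapprox K^{-7L}.
\]
For $-D\le x\le0$ the coefficient of $\sin ny$ in $u_4$ is $k_0^{-1}\sin k_0x$, so $\norm{u_4}^2\geq cK^{-3}$.

On the range of $1-\Pi$ we have $H\geq n$. Let $u_5=H^{-1}(1-\Pi)g$ on $\R\times(0,\pi)$, so that $\norm{u_5}\le\norm g/n$. In each mode $H^{-1}$ has the kernel $e^{-\kappa\abs{x-x'}}/(2\kappa)$ with $\kappa\geq K^{6L}$. Hence $u_5$ is $O(K^{-\infty})$ in $H^1$ outside $-3D\le x\le2D$. Let $\chi_2(x)$ be a smooth cutoff at scale $D$ which equals one on this range, and put $u=u_4+\chi_2u_5$. Then $Hu=g+O(K^{-\infty})$ in $L^2$, $\norm u\geq\norm{u_4}$, and
\[
\J(u)\le\int\abs{u_4}\abs g+Cs^{-1}\norm g^2+O(K^{-\infty})\lessapprox K^{-7L}.
\]
This proves Proposition~\ref{prop:quasi} and hence Theorem~\ref{thm:lower}.

\section{Decay rates for the damped wave equation}\label{sec:time}
Let $\beta\geq0$. By \cite[Proposition 2.4]{AL}, which rests on \cite[Theorem 2.4]{BT}, invertibility of $P(s)$ for all real $s$ and the bound $\norm{P(s)^{-1}}\lesssim s^\beta$ imply $\En(t)\lesssim t^{-1/(1+\beta)}$. So Theorem~\ref{thm:decay} follows from Theorem~\ref{thm:upper}, with a smaller $\delta$ in (c).

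For Theorem~\ref{thm:slow}, take the damping from Theorem~\ref{thm:lower} and let $0<\beta<7/12$. For every large $t$ there is $s=s_j$ with $4t\le s^{1+\beta}\le Ct$. Choose $z$ with $\norm z=1$ and $\norm{P(s)z}\le2s^{-\beta}$, and put $U_0=(z,isz)$. Then $(is+A)U_0=(0,P(s)z)$ and $\norm{U_0}_{\mathcal H}\geq s$. In particular $\norm{U_0}_{D(A)}\le Cs\norm{U_0}_{\mathcal H}$. By Duhamel's formula and contractivity,
\[
\norm{e^{-tA}U_0-e^{ist}U_0}_{\mathcal H}\le2ts^{-\beta}\le\tfrac12\norm{U_0}_{\mathcal H}.
\]
Therefore $\En(t)\geq c/s\geq ct^{-1/(1+\beta)}$. As $\beta$ increases to $7/12$, the exponent $1/(1+\beta)$ decreases to $12/19$. This proves Theorem~\ref{thm:slow}.

\begin{thebibliography}{99}
\bibitem{AL} N. Anantharaman and M. L\'eautaud, \emph{Sharp polynomial decay rates for the damped wave equation on the torus}, with an appendix by S. Nonnenmacher, Anal. PDE 7 (2014), 159--214.
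\bibitem{BT} A. Borichev and Y. Tomilov, \emph{Optimal polynomial decay of functions and operator semigroups}, Math. Ann. 347 (2010), 455--478.
\bibitem{BH} N. Burq and M. Hitrik, \emph{Energy decay for damped wave equations on partially rectangular domains}, Math. Res. Lett. 14 (2007), 35--47.
\bibitem{BZ} N. Burq and M. Zworski, \emph{Rough controls for Schr\"odinger operators on 2-tori}, Ann. H. Lebesgue 2 (2019), 331--347.
\bibitem{DK} K. Datchev and P. Kleinhenz, \emph{Sharp polynomial decay rates for the damped wave equation with H\"older-like damping}, Proc. Amer. Math. Soc. 148 (2020), 3417--3425.
\bibitem{DKP} K. Datchev, P. Kleinhenz and A. Prouff, \emph{Geometry of wave damping on the torus}, arXiv:2509.05239.
\bibitem{Deng} Z. Deng, \emph{Endpoint exclusion for bounded damping on the standard flat two-torus}, arXiv:2611.26631.
\bibitem{Jaffard} S. Jaffard, \emph{Contr\^ole interne exact des vibrations d'une plaque rectangulaire}, Portugal. Math. 47 (1990), 423--429.
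\bibitem{K19} P. Kleinhenz, \emph{Stabilization rates for the damped wave equation with H\"older-regular damping}, Comm. Math. Phys. 369 (2019), 1187--1205.
\bibitem{K22} P. Kleinhenz, \emph{Decay rates for the damped wave equation with finite regularity damping}, arXiv:1910.06372.
\bibitem{KW} P. Kleinhenz and R. P. T. Wang, \emph{Sharp polynomial decay for polynomially singular damping on the torus}, arXiv:2210.15697.
\bibitem{LR} Z. Liu and B. Rao, \emph{Characterization of polynomial decay rate for the solution of linear evolution equation}, Z. Angew. Math. Phys. 56 (2005), 630--644.
\bibitem{Nazarov} F. L. Nazarov, \emph{Local estimates for exponential polynomials and their applications to inequalities of the uncertainty principle type}, St. Petersburg Math. J. 5 (1994), 663--717.
\bibitem{Shin} H. Shin, \emph{From rough local mass to logarithmic spectral ladders for damped waves}, arXiv:2606.15218.
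\bibitem{Stahn} R. Stahn, \emph{Optimal decay rate for the wave equation on a square with constant damping on a strip}, Z. Angew. Math. Phys. 68 (2017), Art. 36.
\bibitem{Sun} C. Sun, \emph{Sharp decay rate for the damped wave equation with convex-shaped damping}, arXiv:2106.11782.
\end{thebibliography}

\end{document}
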